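\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\makeatletter
\let\c@equation\c@subsection
\makeatother
\renewcommand{\theequation}{\thesection.\arabic{subsection}}
\renewcommand{\subsection}[1]{\refstepcounter{subsection}\par\medskip
\noindent\textbf{(\thesubsection)\ #1.}\ \ignorespaces}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\St}{\mathsf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
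\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\gn}{(\!(g,n)\!)}
\newcommand{\hh}{(\!(\hbar)\!)}
\DeclareMathOperator{\CCh}{\mathbb{C}h}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Feynman transform in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Graph complexes have become a principal source of information on the unstable
cohomology of moduli spaces of curves. The complexes in question are examples
of the Feynman transform $\FF\cA$ of a modular operad $\cA$, introduced by
Getzler and Kapranov \cite{GK}. The homology of $\FF\cA$ can seldom be
calculated, but the main theorem of \cite{GK} determines its Euler
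characteristic, by an identity of symmetric functions:
\begin{equation}\label{intro-GK}
\CCh(\FF\cA)=\Log\bigl(\exp(-\Delta)\Exp(\CCh(\cA))\bigr).
\end{equation}
The right-hand side is a Gaussian integral in infinitely many variables. It
involves so much cancellation that one cannot read off from it the size of the
Euler characteristic in genus $g$, or even whether it vanishes.

In this paper, we evaluate the integral in closed form, and expand its
coefficients of positive weight to all orders in $1/g$. We do this for every
modular operad, graded by weight, which is commutative in weight $0$ and grows
at most exponentially in each higher weight. The example which we have in mind
is the homology of the moduli spaces $\Mbar_{g,n}$ of stable curves, whose
Feynman transform calculates the graded pieces $\gr^W_kH^\bullet_c(\cM_{g,n})$
of the weight filtration.

Until now, \eqref{intro-GK} has been made explicit one operad, or one weight,
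at a time. The associative operad is treated in Section~9 of \cite{GK}.
Borinsky \cite{Bo2} found the asymptotics for the commutative and associative
operads, and Borinsky and Vogtmann \cite{BV} those for the Lie operad. The
commutative case is the weight $0$ part of the cohomology of $\cM_{g,n}$
\cite{CGP}, \cite{CFGP}. Payne and Willwacher gave generating functions in
weights $2$ and $11$ \cite{PW2}, \cite{PW3}. Canning, Larson, Payne and
Willwacher treated weight $13$, and found the asymptotics for $\cM_g$ in weight
$11$ and in Hodge type $(15,0)$ \cite{CLPW1}, \cite{CLPW2}; estimates uniform in
$n$ for these two cases are in \cite{PW4}. Each of these calculations starts
from a description of the relevant cohomology of $\Mbar_{g,n}$ for all $g$ and
$n$, and such a description exists only in a few low degrees. Our method needs
no more than an upper bound for the dimension.

The model for our calculation is Stirling's series, the expansion of
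$\int\exp((e^x-1-x)/\hbar)\,dx$ around $x=0$. The growth of its coefficients is
governed by the neighbouring critical points $x=\pm2\pi i$. If a source $p$ is
added, the critical point moves to $x=\log(1+p)$, and its neighbours are reached
by letting $p$ travel around $-1$. This suggests that the Feynman transform in
large genus should be governed by its own monodromy in small genus.

Our main result, Theorem \eqref{main}, makes this precise. Let
$\sum_g\hbar^{g-1}f_g^+$ be the part of $\CCh(\FF\cA)$ of positive weight. We
show that $f^+_h$ may be continued analytically in the first power sum $p_1$.
Let $D_h$ be its variation around $p_1=-1$, and put
$$
\sum_mc_m\hbar^m=e^{-p_1/\hbar}\Bigl(\exp\Bigl(\sum_{h=0}^\infty
(2\pi i\hbar)^{h-1}D_h\Bigr)-1\Bigr).
$$
Then, coefficient by coefficient, there is an asymptotic expansion
\begin{equation}\label{intro-main}
f^+_g\sim\frac{2}{(2\pi)^g}\sum_m\re(i^{-g}c_m)\,(g-2-m)!\,,\qquad g\to\infty.
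\end{equation}

For moduli spaces of curves, the leading terms of \eqref{intro-main} involve
only the genera $0$ and $1$, where everything is known. In this way, we find the
asymptotics of the weight $k$ Euler characteristic of $\cM_{g,n}$ for all $k>0$
and all $n$, together with the action of $\Sy_n$ (Theorem \eqref{weights}). This
determines the order of growth of the cohomology itself: for all large $g$,
\begin{equation}\label{intro-dim}
(cg)^g\le\dim\gr^W_kH_c^\bullet(\cM_{g,n})\le(Cg)^g,
\qquad k\notin\{0,1,3,5,7,9\},
\end{equation}
with positive constants $c$ and $C$ depending on $k$ and $n$. In the five odd
weights which are excluded, the cohomology is zero \cite{AC}, \cite{BFP}. We also
prove that all but finitely many Hodge types $(a,b)$ occur in $H^\bullet_c(\cM_g)$
with this order of growth (Theorem \eqref{hodge}).

One case of \eqref{intro-dim} remains open. In weight $0$, Borinsky's theorem
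gives the lower bound for $\cM_g$ when $g$ is even, but only $(cg)^{g/2}$ when $g$
is odd; the Euler characteristic is too small to give more, and we have not
improved on this.

The paper is arranged as follows. Section~1 fixes notation and recalls
\eqref{intro-GK}. In Section~2, we evaluate the Gaussian integral. Section~3 sets
up a calculus for factorially divergent series, which is used in Section~4 to
prove \eqref{intro-main}. In Section~5, we verify the hypotheses for the homology
of $\Mbar_{g,n}$ and calculate the monodromy in genus $0$ and $1$. Section~6
contains the applications to $\cM_{g,n}$.

\section{Characteristics of bigraded modular operads}

We refer to \cite{GK} for modular operads and the Feynman transform. Vector
spaces are over a field of characteristic $0$. Throughout, $T=2\pi i$ and $\mu$
is the M\"obius function.

\subsection{Symmetric functions}
Let $\Lambda=\Q[\![p_1,p_2,\dots]\!]$ be the ring of symmetric functions. For a
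partition $\nu=(1^{m_1}2^{m_2}\dots)$, put $|\nu|=\sum dm_d$,
$p_\nu=\prod p_d^{m_d}$ and $z_\nu=\prod d^{m_d}m_d!$. A finite-dimensional complex
$V$ of $\Sy_n$-modules has characteristic
$$
\ch_n(V)=\sum_{|\nu|=n}\chi_V(\nu)\frac{p_\nu}{z_\nu},
$$
where $\chi_V(\nu)$ is the supertrace of a permutation of cycle type $\nu$. The
trivial representation has characteristic $h_n$; thus $h_1=p_1$,
$h_2=\frac12(p_1^2+p_2)$ and $\sum h_n=\exp(\sum p_d/d)$.

Give $p_d$ degree $d$ and $\hbar$ degree $2$. Let $\Omega$ be the ring of sums
$\sum_{d\ge d_0}\omega_d$, where $\omega_d\in\Q[\hbar^{\pm1},p_1,p_2,\dots]$ is
homogeneous of degree $d$. It contains $\Lambda\hh$. We work in
$\Omega[\![u,v]\!]$, and say that $u^av^b$ has \emph{weight} $a+b$. Let $\psi_d$ be
the continuous ring endomorphism sending $p_n$, $\hbar$, $u$, $v$ to $p_{dn}$,
$\hbar^d$, $u^d$, $v^d$. If all terms of $f$ have positive degree, put
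$$
\Exp(f)=\exp\sum_{d=1}^\infty\frac{\psi_df}{d},\qquad
\Log(1+f)=\sum_{d=1}^\infty\frac{\mu(d)}{d}\psi_d\log(1+f).
$$
These operations are mutually inverse. Writing $\partial_d=\partial/\partial p_d$,
the Laplacian is
$$
\Delta=\sum_{d=1}^\infty\hbar^d\Bigl(\frac d2\partial_d^2+\partial_{2d}\Bigr).
$$
It preserves the degree, and is locally nilpotent in each degree.

\subsection{Bigraded modular operads}
A modular operad $\cA$ is bigraded if
$\cA\gn=\bigoplus_{a,b\ge0}\cA^{a,b}\gn$, where each summand is a
finite-dimensional complex of $\Sy_n$-modules and the compositions add bidegrees.
(A single grading is the case $b=0$.) Its part of weight $k$ is
$\cA^k=\bigoplus_{a+b=k}\cA^{a,b}$, and its characteristic is
$$
\CCh(\cA)=\sum_{2(g-1)+n>0}\ \sum_{a,b}\hbar^{g-1}u^av^b\ch_n(\cA^{a,b}\gn).
$$
We give the dual of $\cA^{a,b}$ bidegree $(a,b)$ as well. The complex
$\FF\cA\gn$ is a sum over isomorphism classes of stable graphs, each of which
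contributes the coinvariants of a twisted tensor product, over its vertices, of
the duals of the spaces $\cA(\!(g(x),n(x))\!)$. It is therefore bigraded.

\begin{theorem}[Getzler--Kapranov]\label{GK}
$\Exp(\CCh(\FF\cA))=\exp(-\Delta)\Exp(\CCh(\cA))$.
\end{theorem}

This is Theorem 8.13 of \cite{GK} and its corollary. The additional gradings do
not affect the proof, and the formula is commonly used with them; see \cite{G2}
and \cite{CFGP}.

\begin{definition}
A bigraded modular operad $\cA$ is \emph{connected} if $\cA^0\gn$ is the trivial
representation of $\Sy_n$, in homological degree $0$, whenever $2(g-1)+n>0$. It
has \emph{exponential growth} if for each $k$, there is a constant $C$ such that
$\dim\cA^k\gn\le C^{g+n}$ for all $g$ and $n$.
\end{definition}

The homology of any modular operad of path-connected spaces of finite type,
weighted by homological degree, is connected in this sense.

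\begin{proposition}\label{upper}
Let $\cA$ have exponential growth. For each $k$ and $n$, there is a constant $C$
such that $\dim(\FF\cA)^k\gn\le(Cg)^g$ for all $g\ge2$.
\end{proposition}
\begin{proof}
A stable graph of genus $g$ with $n$ legs has $V\le2g-2+n$ vertices and
$E\le3g-3+n$ edges. Up to isomorphism, it is obtained by choosing a rooted plane
spanning tree (at most $4^V$ ways), the genera of the vertices ($2^{V+g}$ ways),
the positions of the legs ($V^n$ ways), and a multiset of at most $g$ further
edges. The number of such multisets is at most
$\binom{V^2+g}{g}\le(V^2+g)^g/g!\le(C_1g)^g$. The weight may be distributed among
the vertices in at most $2^{V+k}$ ways, and each of the resulting tensor products
has dimension at most $C_2^{g+2E+n}$.
\end{proof}

\section{The Gaussian integral in closed form}

Let $\cA$ be connected. Write $\CCh(\cA)=A_0+A_+$ and $\CCh(\FF\cA)=F_0+F_+$,
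separating weight $0$ from positive weight. We will regard $A_+$ as a perturbation
of $A_0$.

\subsection{Expectation values}
Let $E_n=\exp(\sum_mp_{nm}/m)=\psi_n\sum_mh_m$. By connectedness,
\begin{equation}\label{A0}
A_0=\frac{E_1}{\hbar(1-\hbar)}-\frac{1+h_1+h_2}{\hbar}-1.
\end{equation}
For $f\in\Omega[\![u,v]\!]$, define
$$
\langle f\rangle=\frac{\exp(-\Delta)\bigl(f\Exp(A_0)\bigr)}{\exp(-\Delta)\Exp(A_0)}.
$$
This operation does not lower degrees, and is continuous and linear over series in
$\hbar$, $u$ and $v$. Dividing \eqref{GK} by its part of weight $0$, we obtain
\begin{equation}\label{Fplus}
\Exp(F_+)=\langle\Exp(A_+)\rangle.
\end{equation}

\begin{lemma}\label{parts}
For all $d\ge1$,
$$
\sum_{n|d}\frac{\langle fE_n\rangle}{\hbar^n(1-\hbar^n)}
=\frac{1+p_d}{\hbar^d}\langle f\rangle-\langle d\,\partial_df\rangle.
$$
\end{lemma}
\begin{proof}
Let $\epsilon_d$ equal $\hbar^{d/2}$ if $d$ is even, and $0$ if $d$ is odd. The
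commutator $[\Delta,p_d]=d\hbar^d\partial_d+\epsilon_d$ commutes with $\Delta$, so
that
$$
\exp(-\Delta)\,(p_d+d\hbar^d\partial_d+\epsilon_d)=p_d\exp(-\Delta)
$$
as operators. Now $d\,\partial_dE_n$ equals $nE_n$ if $n|d$, and vanishes otherwise.
Hence, by \eqref{A0},
$$
d\hbar^d\partial_d\log\Exp(A_0)
=\hbar^d\sum_{n|d}\frac{E_n}{\hbar^n(1-\hbar^n)}-1-p_d-\epsilon_d.
$$
Apply the operator identity to $f\Exp(A_0)$; the terms $p_d+\epsilon_d$ on the left
cancel, and the lemma follows.
\end{proof}

\subsection{The series $U$}
Let $B_j(X)$ be the Bernoulli polynomials, and put
$$
\beta_j(X)=\frac{B_{j+1}(X)-B_{j+1}(0)}{j(j+1)},\qquad
b_n=\sum_{d|n}\mu(n/d)(1+p_d)\hbar^{n-d}.
$$
All terms of $b_n-1$ have degree at least $n$. Define
\begin{equation}\label{Un}
\log U_n(X)=X\log\bigl((1-\hbar^n)b_n\bigr)
-\sum_{j=1}^\infty\beta_j(X)\Bigl(\frac{n\hbar^n}{b_n}\Bigr)^j.
\end{equation}
Up to normalization, these are the ratios of Stirling series introduced by
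Songhafouo Tsopm\'en\'e and Turchin \cite{ST}, and used in \cite{PW2} and
\cite{PW3}. Given variables $\lambda=(\lambda_1,\lambda_2,\dots)$, put
$$
X_n=\frac1n\sum_{d|n}\mu(n/d)\lambda_d,\qquad U=\prod_{n=1}^\infty U_n(X_n).
$$
Then $U$ is a power series in $\hbar,p_1,p_2,\dots$, each coefficient of which is a
polynomial in $\lambda$. If $\nu=(1^{m_1}2^{m_2}\dots)$, let
$\lambda^\nu=\prod\lambda_d^{m_d}$, and let $U_\nu$ be the coefficient of
$\lambda^\nu$ in $U$.

\begin{theorem}\label{closed}
We have $\langle p_\nu/z_\nu\rangle=U_\nu$. Consequently, if
$\Exp(A_+)=\sum_\nu a_\nu(\hbar,u,v)\,p_\nu/z_\nu$, then
$$
F_+=\Log\sum_\nu a_\nu U_\nu.
$$
\end{theorem}
\begin{proof}
Since $\lambda_d=\sum_{n|d}nX_n$, we have
$$
e_\lambda:=\sum_\nu\lambda^\nu\frac{p_\nu}{z_\nu}
=\exp\Bigl(\sum_d\frac{\lambda_dp_d}{d}\Bigr)=\prod_nE_n^{X_n}.
$$
We must show that $\langle e_\lambda\rangle=U$. Take $f=e_\lambda$ in \eqref{parts}.
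As $d\,\partial_de_\lambda=\lambda_de_\lambda$, M\"obius inversion gives
$$
\langle e_\lambda E_n\rangle=(1-\hbar^n)(b_n-n\hbar^nX_n)\langle e_\lambda\rangle.
$$
Multiplication by $E_n$ increases $X_n$ by $1$, and leaves the other $X_m$
unchanged. On the other hand, $\beta_j(X+1)-\beta_j(X)=X^j/j$, so that
$$
U_n(X+1)=(1-\hbar^n)(b_n-n\hbar^nX)U_n(X).
$$
Both $\langle e_\lambda\rangle$ and $U$ equal $1$ at $X=0$. They therefore agree when
the $X_n$ are non-negative integers, almost all zero. Their coefficients are
polynomials in the $X_n$, so they agree identically. The last assertion follows
from \eqref{Fplus}.
\end{proof}

\section{Factorially divergent series}

The calculus of this section is due in essence to Bender \cite{Be}, and its
formulation by means of derivations to Borinsky \cite{Bo1}; it is an elementary
form of \'Ecalle's alien calculus. We need it with two conjugate rates of growth
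and with coefficients in a Banach algebra, so we give the proofs.

\subsection{Admissible series}
Let $R$ be a commutative complex Banach algebra with unit. For
$f=\sum f_j\hbar^j\in R\hh$, write $f_{<M}=\sum_{j<M}f_j\hbar^j$. Put $w_0=1$ and
$w_j=(j-1)!/(2\pi)^j$ for $j\ge1$, and for $M\in\Z$, let
$$
\cG_M=\{f\in R\hh\mid\|f_j\|=O(w_{j-M})\text{ as }j\to\infty\}.
$$
Thus $\hbar\cG_M=\cG_{M+1}\subset\cG_M$. Introduce the two series
$$
\Phi_\pm=\sum_{j=1}^\infty\frac{(j-1)!}{(\pm T)^{j+1}}\hbar^j\in\cG_0.
$$
We call $f\in R\hh$ \emph{admissible} if there are $\St_+f,\St_-f\in R\hh$ such that
\begin{equation}\label{admissible}
f-(\St_+f)_{<M}\Phi_+-(\St_-f)_{<M}\Phi_-\in\cG_M
\end{equation}
for all $M$. It suffices to check this for large $M$. The series $\St_\pm f$ are
unique: if $f=0$, and $c_\pm$ are their coefficients in the lowest order in which one
of them is non-zero, then $c_++(-1)^jc_-\to0$ as $j\to\infty$, which is absurd.

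We call $f$ \emph{negligible} if $\|f_j\|\le C^j\lfloor j/2\rfloor!$ for some $C$ and
all large $j$. A negligible series, in particular a convergent one, lies in every
$\cG_M$; it is admissible, with $\St_\pm f=0$. A bounded linear map between Banach
algebras, applied to the coefficients, preserves admissibility and commutes with
$\St_\pm$.

\begin{proposition}\label{calculus}
(a) The admissible series form a subalgebra of $R\hh$, and $\St_\pm$ satisfy the
Leibniz rule.

\noindent(b) If $f$ is admissible, and $f$ and $\St_\pm f$ lie in $R[\![\hbar]\!]$, then
$\exp(f)$ is admissible, and $\St_\pm\exp(f)=\exp(f)\,\St_\pm f$.
\end{proposition}
\begin{proof}
For fixed $M\ge1$, we have
\begin{equation}\label{convolution}
\sum_{l=M}^{j-M}w_lw_{j-l}=O(w_{j-M}).
\end{equation}
Indeed, the two extreme terms equal $w_Mw_{j-M}$, and by the logarithmic convexity
of the factorial, each of the others is at most $w_{M+1}w_{j-M-1}=O(w_{j-M}/j)$.
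Let $\cG=\cG_0\cap R[\![\hbar]\!]$, with the norm $\sup_j\|f_j\|/w_j$. The case $M=1$
of \eqref{convolution} shows that multiplication is bounded on $\cG$. Thus $\cG$ is a
Banach algebra for an equivalent norm, and is closed under entire functions.

Multiplication by $\hbar^{\pm1}$ preserves admissibility and commutes with $\St_\pm$.
In proving (a), we may therefore suppose that the two factors $f$ and $h$, and their
images under $\St_\pm$, are power series. Then $f,h\in\cG$, by \eqref{admissible}
with $M=0$. Fix $M\ge1$, write $f=f_{<M}+f'$ and $h=h_{<M}+h'$, and denote congruence
modulo $\cG_M$ by $\equiv$. By \eqref{convolution}, $f'h'$ and $f'^2$ lie in
$\hbar^M\cG$. Moreover, if $c\in R[\![\hbar]\!]$ is convergent, then
$c-c_{<M}\in\hbar^M\cG$, and so
$$
cf'\equiv c_{<M}f'\equiv\sum_\pm(c\,\St_\pm f)_{<M}\Phi_\pm.
$$
The same holds for $h$. It follows that
$$
fh\equiv h_{<M}f'+f_{<M}h'\equiv\sum_\pm(h\,\St_\pm f+f\,\St_\pm h)_{<M}\Phi_\pm,
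$$
proving (a). For (b), take $c=\exp(f_{<M})$, which is convergent and agrees with
$\exp(f)$ modulo $\hbar^M$. Then $\exp(f)=c(1+f'+f'^2k)$ with $k\in\cG$, and hence
$$
\exp(f)\equiv cf'\equiv\sum_\pm(\exp(f)\,\St_\pm f)_{<M}\Phi_\pm.\qedhere
$$
\end{proof}

If the coefficients of an admissible series $f$ lie in a nilpotent ideal, then
$\exp(f)$ and $\log(1+f)$ are polynomials in $f$. The chain rule then holds for them
by (a), whether or not $f$ and $\St_\pm f$ have poles.

\section{The characteristic in large genus}

\subsection{Monodromy}
Put $t=\log(1+p_1)$, and let $\cE\subset\C[\![p_1]\!]$ be the algebra of series which
are entire functions of $t$. The monodromy around $p_1=-1$ is the automorphism $\tau$
of $\cE$ which sends $t$ to $t+T$. We say that a series has coefficients in $\cE$ if
the coefficient of every monomial in $\hbar,u,v,p_2,p_3,\dots$ lies in $\cE$, and we
apply $\tau$ to such a series coefficient by coefficient. Note that $\tau$ fixes
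polynomials in $p_1$.

\begin{theorem}\label{main}
Let $\cA$ be a connected bigraded modular operad of exponential growth, and let
$F_+=\sum_g\hbar^{g-1}f_g^+$ be the part of $\CCh(\FF\cA)$ of positive weight.

\noindent(a) The series $F_+$ has coefficients in $\cE$.

\noindent(b) Put $D_h=\tau f_h^+-f_h^+$, and
$$
\Theta=e^{-p_1/\hbar}\Bigl(\exp\Bigl(\sum_{h=0}^\infty(T\hbar)^{h-1}D_h\Bigr)-1\Bigr).
$$
Fix a monomial $u^av^bp_\nu$. Let $e_g$ be its coefficient in $f_g^+$, and let
$\sum_mc_m\hbar^m\in\C\hh$ be its coefficient in $\Theta$. Then for every $M$, as
$g\to\infty$,
$$
e_g=\frac{2}{(2\pi)^g}\sum_{m<M}\re(i^{-g}c_m)\,(g-2-m)!
+O\Bigl(\frac{(g-2-M)!}{(2\pi)^g}\Bigr).
$$
\end{theorem}

The idea of the proof is to write the unknown perturbation $\Exp(A_+)$ as an integral
of the exponentials $e_\lambda$ over a compact torus. This reduces the theorem to a
statement about the explicit series $U$.

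\subsection{Series of exponential type}
We say that $f=\sum_{l,\nu}f_{l,\nu}\hbar^lp_\nu/z_\nu\in\Lambda\hh$ has exponential
type if there are constants $K$ and $C\ge1$ such that
$|f_{l,\nu}|\le KC^{l+|\nu|}$. Equivalently, $f$ is majorized, coefficient by
coefficient, by a series of the form
$$
\frac{K\hbar^{l_0}}{1-C\hbar}\exp\Bigl(\sum_d\frac{C^dp_d}{d}\Bigr).
$$
The product of two such majorants is majorized by one with $C$ replaced by $2C$, and
the image of one under $\psi_e$ by one with $C$ replaced by $eC$. Thus the series of
exponential type form a ring, stable under the operations $\psi_e$.

Fix $N$, and let $R_N$ be the quotient of $\C[p_1,p_2,\dots]$ by the monomials of
degree greater than $N$. It is a Banach algebra, with norm
$\|\sum x_\nu p_\nu\|=\sum|x_\nu|4^{-|\nu|}$. For $\rho\ge2$, let $\TT$ be the compact
torus $\{\lambda\mid|\lambda_d|=\rho^d\text{ for all }d\}$, with its invariant
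probability measure $d\lambda$. Let $R=C(\TT,R_N)$ be the Banach algebra of continuous
functions from $\TT$ to $R_N$. We may regard $U$ as an element of $R[\![\hbar]\!]$.

\begin{lemma}\label{StU}
The series $U$ is admissible over $R$, and
$\St_\pm U=e^{\mp Tp_1/\hbar}(e^{\pm T\lambda_1}-1)\,U$.
\end{lemma}
\begin{proof}
We first consider the factor $U_1$, for which $X_1=\lambda_1$ and $b_1=1+p_1$. The
only poles of $ze^{Xz}/(e^z-1)=\sum B_j(X)z^j/j!$ in the disk $|z|\le3\pi$ are
$z=\pm T$. By the residue theorem,
$$
\frac{B_j(X)}{j!}=-\sum_\pm\frac{e^{\pm TX}}{(\pm T)^j}+O\bigl((3\pi)^{-j}\bigr),
$$
uniformly for bounded $X$. Hence
$$
-\beta_j(\lambda_1)=(j-1)!\sum_\pm\frac{e^{\pm T\lambda_1}-1}{(\pm T)^{j+1}}
+O\bigl((j-1)!\,(3\pi)^{-j}\bigr).
$$
In $R_N$, we have $\|(1+p_1)^{-j}\|=O(j^N)$, and
$$
\frac{(j-1)!}{(\pm T)^{j+1}}(1+p_1)^{-j}
=\sum_{r=0}^N\frac{(\mp Tp_1)^r}{r!}\,\frac{(j+r-1)!}{(\pm T)^{j+r+1}}
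$$
is the coefficient of $\hbar^j$ in $e^{\mp Tp_1/\hbar}\Phi_\pm$. The first term of
\eqref{Un} is convergent. It follows that $\log U_1(\lambda_1)$ is admissible, with
\begin{equation}\label{StU1}
\St_\pm\log U_1(\lambda_1)=e^{\mp Tp_1/\hbar}(e^{\pm T\lambda_1}-1).
\end{equation}

Next, we show that $\sum_{n\ge2}\log U_n(X_n)$ is negligible. On $\TT$, we have
$|X_n|\le\rho^n$. If $|\hbar|\le\frac18$, then
$\|b_n-1\|\le\frac14+\frac54\cdot\frac17<\frac12$. By Cauchy's inequality, the
coefficient of $\hbar^m$ has norm at most $8^m$ in $\log((1-\hbar^n)b_n)$, and at most
$2^j8^m$ in $b_n^{-j}$. The first of these series is congruent to $\log(1+p_n)$ modulo
$\hbar^{\lceil n/2\rceil}$. The first terms of \eqref{Un} thus contribute at most
$2m\rho^{2m}8^m$ to the norm of the coefficient of $\hbar^m$, for $m>0$.

Since $|B_l(0)|\le l!$, we have $|B_{j+1}(X)|\le(|X|+j+1)^{j+1}$, and so
$$
|\beta_j(X_n)|\le(\rho^n+j+1)^{j+1}\le\rho^{2nj}(j+2)^{j+1}\le C_1^{nj}j!
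$$
with $C_1$ depending only on $\rho$. The remaining terms of \eqref{Un} therefore
contribute at most
$$
\sum_{n\ge2,\ nj\le m}C_1^{nj}\,j!\,(2n)^j\,8^m\le C_2^m\lfloor m/2\rfloor!\,,
$$
as claimed.

Thus $\log U$ is admissible, and $\St_\pm\log U$ is given by \eqref{StU1}. Write
$\log U=\ell_0+\ell_1$, where $\ell_0$ is obtained by setting all $p_d$ to zero. Both
terms are admissible. Proposition \eqref{calculus}(b) applies to $\ell_0$, since
$\St_\pm\ell_0=e^{\pm T\lambda_1}-1$ has no pole, while the coefficients of $\ell_1$ lie
in a nilpotent ideal. The lemma follows by the Leibniz rule.
\end{proof}

\begin{proposition}\label{Stf}
If $f$ has exponential type, then $\langle f\rangle$ has coefficients in $\cE$, it is
admissible over $R_N$ for every $N$, and
$$
\St_\pm\langle f\rangle=e^{\mp Tp_1/\hbar}\bigl(\tau^{\pm1}\langle f\rangle-\langle f\rangle\bigr).
$$
\end{proposition}
\begin{proof}
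Suppose that $|f_{l,\nu}|\le KC^{l+|\nu|}$, take $\rho=2C$, and put
$$
\hat f=\sum_l\hbar^l\sum_\nu f_{l,\nu}\lambda^{-\nu}.
$$
The inner sum is a continuous function on $\TT$, bounded by $KC^l\sum_\nu2^{-|\nu|}$, and
$\sum_\nu2^{-|\nu|}$ is finite. Thus $\hat f$ is a convergent element of $R\hh$. By
Theorem \eqref{closed} and the orthogonality of the characters of $\TT$,
$$
\langle f\rangle=\int_\TT\hat f\,U\,d\lambda.
$$
Integration is a bounded linear map from $R$ to $R_N$. By \eqref{calculus} and
\eqref{StU}, $\langle f\rangle$ is admissible, and
$$
\St_\pm\langle f\rangle=e^{\mp Tp_1/\hbar}\int_\TT\hat f\,(e^{\pm T\lambda_1}-1)\,U\,d\lambda.
$$

It remains to interpret the factor $e^{\pm T\lambda_1}$. We have
$$
U_1(\lambda_1)=e^{\lambda_1t}(1-\hbar)^{\lambda_1}
\exp\Bigl(-\sum_j\beta_j(\lambda_1)e^{-jt}\hbar^j\Bigr).
$$
For $n\ge2$, $b_n$ is a polynomial in $e^t$, and $b_n-1$ lies in the ideal generated by
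$p_n$ and $\hbar^{\lceil n/2\rceil}$. Hence the coefficient in $U$ of any monomial in
$\hbar,p_2,p_3,\dots$ is $e^{\lambda_1t}$ times a polynomial in $\lambda$ and $e^{\pm t}$.
It is entire in $t$, and the substitution $t\mapsto t\pm T$ multiplies it by
$e^{\pm T\lambda_1}$. Each coefficient of $\langle f\rangle$ is a finite sum of integrals
of such functions against continuous functions on the compact space $\TT$. It is
therefore entire, and
$\tau^{\pm1}\langle f\rangle=\int\hat f\,e^{\pm T\lambda_1}U\,d\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \eqref{main}]
A supertrace is bounded by the dimension, so the coefficient of each $u^av^b$ in $A_+$
has exponential type. The same is true of $\Exp(A_+)$, since its coefficients are
polynomials in the images of those of $A_+$ under the operations $\psi_e$. Let
$W=\langle\Exp(A_+)\rangle$, which equals $1$ in weight $0$. We work over the
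finite-dimensional algebra $R_N[u,v]/(u,v)^{k+1}$, where $N$ and $k$ are arbitrary. By
\eqref{Stf}, $W$ and $\log W$ have coefficients in $\cE$ and are admissible, and
$$
\St_+\log W=\frac{\St_+W}{W}=e^{-Tp_1/\hbar}\Bigl(\frac{\tau W}{W}-1\Bigr).
$$
By \eqref{Fplus},
$$
F_+=\log W+\sum_{d\ge2}\frac{\mu(d)}{d}\psi_d\log W,
$$
and only the terms with $d\le k$ are non-zero in our quotient. The terms with $d\ge2$ do
not involve $p_1$. This proves (a), and shows that $\tau W/W=\exp(\tau F_+-F_+)$. These
terms are also negligible, because $\log W$ lies in some $\cG_M$ and $\psi_d$ replaces
$\hbar$ by $\hbar^d$. Therefore $F_+$ is admissible, and
$$
\St_+F_+=e^{-Tp_1/\hbar}\bigl(\exp(\tau F_+-F_+)-1\bigr).
$$
Replacing $\hbar$ by $T\hbar$ turns this series into $\Theta$. Since $F_+$ is real,
$\St_-F_+$ is the complex conjugate of $\St_+F_+$, by uniqueness. Finally, the
coefficient of $\hbar^{g-1}$ in $T^{-m}\hbar^m\Phi_+$ is $(g-2-m)!/T^g$. Thus (b) is the
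assertion \eqref{admissible} for $F_+$.
\end{proof}

\begin{corollary}\label{growth}
In the notation of \eqref{main}, suppose that some $c_m$ has non-zero real part and some
$c_m$ has non-zero imaginary part. Then there are an integer $r$ and a real number
$c\ne0$, both depending on $g$ modulo $4$, such that $e_g\sim c\,(g+r)!/(2\pi)^g$. The
homology of $(\FF\cA)^{a,b}\gn$, where $n=|\nu|$, has dimension $g^ge^{O(g)}$.
\end{corollary}
\begin{proof}
Take the first $m$ for which $\re(i^{-g}c_m)\ne0$. The dimension of the homology is at
least $|e_g|$, and it is bounded above by \eqref{upper}.
\end{proof}

\section{The homology operad of the moduli spaces of stable curves}

\subsection{The weight spectral sequence}
Let $\cH$ be the modular operad $H_\bullet(\Mbar_{g,n},\C)$, bigraded by letting
$\cH^{a,b}\gn$ be the dual of $H^{a,b}(\Mbar_{g,n})$. It is connected. The complex
$\FF\cH\gn$ is the first page of Deligne's weight spectral sequence for
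$\cM_{g,n}\subset\Mbar_{g,n}$, which degenerates at the next page. Thus the homology of
$(\FF\cH)^{a,b}\gn$ is, as an $\Sy_n$-module, the summand of Hodge type $(a,b)$ of
$\gr^W_{a+b}H^\bullet_c(\cM_{g,n},\C)$; see Section~6 of \cite{GK} and Section~2 of
\cite{PW1}. Write
$$
\CCh(\FF\cH)=\sum_g\hbar^{g-1}f_g,\qquad L=uv.
$$
Then $f_g$ is the sum over $n$ of the equivariant Hodge--Deligne polynomials of the spaces
$\cM_{g,n}$.

We use two results on the cohomology of $\Mbar_{g,n}$.
\begin{enumerate}
\item If $2g-2+n\ge k+2$, then $H_k(\Mbar_{g,n})$ is spanned by the images of the
compositions along stable graphs with one edge (Arbarello and Cornalba, Section~2 of
\cite{AC}).
\item If $k\le9$ is odd, then $H^k(\Mbar_{g,n})=0$ (\cite{AC} for $k\le5$, and
Bergstr\"om, Faber and Payne \cite{BFP} in general).
\end{enumerate}
By (2), the series $f_g$ have no terms of weight $1$, $3$, $5$, $7$ or $9$. The following
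consequence of (1) is close to the finite generation theorems of Tosteson \cite{To} and
Chen \cite{Ch}.

\begin{proposition}
The modular operad $\cH$ has exponential growth.
\end{proposition}
\begin{proof}
Applying (1) and the K\"unneth theorem repeatedly, we see that $H_k(\Mbar_{g,n})$ is
spanned by compositions along stable graphs of classes of degrees $k_x$ at the vertices
$x$, where $\sum k_x=k$ and $2g(x)-2+n(x)\le k_x+1$ whenever $k_x>0$. Call a vertex with
$k_x>0$ special. A special vertex has valence at most $k_x+3\le4k_x$.

A composition of classes of degree $0$ has degree $0$, so we may contract every edge which
has no special end. There remain at most $4k$ edges and $4k+1$ vertices. The special
vertices have bounded genus and valence, and the others carry a one-dimensional space.
Counting the ways to distribute the genus and the legs, we obtain
$$
\dim H_k(\Mbar_{g,n})\le C_k(g+1)^{4k+1}(4k+1)^n.\qedhere
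$$
\end{proof}

Theorem \eqref{main} therefore applies to $\cH$. We now calculate the first terms of $D_0$
and $D_1$.

\subsection{Genus $0$}
Let $N_d=\frac1d\sum_{e|d}\mu(d/e)(1+L^e)$; thus $N_1=1+L$, and $N_d$ is divisible by $L$
for $d\ge2$. Getzler's formula \cite{G1} states that $(L^3-L)f_0$ is obtained from
$\prod_d(1+p_d)^{N_d}$ by omitting the terms of degree at most $2$ in the $p_d$. The
omitted terms are fixed by $\tau$, and $\tau$ multiplies $(1+p_1)^{1+L}=e^{(1+L)t}$ by
$e^{TL}$. Taking the part of positive weight, we find that
\begin{equation}\label{D0}
\frac{D_0}{T}=1+p_1-\frac{e^{TL}-1}{TL(1-L^2)}\,(1+p_1)^{1+L}\prod_{d\ge2}(1+p_d)^{N_d}.
\end{equation}

\subsection{Genus $1$}
Let $V$ be the class of the first cohomology of the universal elliptic curve, and let $I$
be the $\Z[L]$-linear map which takes the class of a local system on $\cM_{1,1}$ to the
Hodge--Deligne polynomial of its compactly supported cohomology. Let $s_k$ be the dimension
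of the space of cusp forms of weight $k$ for $\mathrm{SL}_2(\Z)$. By the theorem of Eichler
and Shimura, $I(1)=L$, $I(\Sym^rV)=0$ for odd $r$, and
$$
I(\Sym^rV)=-1-s_{r+2}(u^{r+1}+v^{r+1}),\qquad r>0\text{ even}.
$$
The Hodge--Deligne polynomial of $\cM_{1,n}$ is
$I\bigl(\prod_{l=1}^{n-1}(1+L-V-l)\bigr)$; see \cite{G3} for both formulas. For odd
$w\ge3$, put
$$
\gamma_w=\sum_{l=1}^{w-1}\frac{(-T)^l}{l!}.
$$

\begin{lemma}\label{D1}
When all $p_d$ are set to zero,
$$
D_1=d(L)+\sum_{w\ge11\text{ odd}}d_w(L)(u^w+v^w),
$$
where $d$ and $d_w$ are power series, $d(L)=\frac12T^2L+O(L^2)$ and
$d_w(0)=-s_{w+1}\gamma_w$. If $s_{w+1}=0$, then $d_w=0$.
\end{lemma}
\begin{proof}
Set $p_d=0$ for $d\ge2$. By the binomial theorem,
\begin{equation}\label{df1}
\frac{\partial f_1}{\partial t}=I\bigl(e^{t(1+L-V)}\bigr)
=e^{t(1+L)}\sum_{r\text{ even}}\frac{t^r}{r!}I(V^r),
\end{equation}
and the value of $D_1$ at $p_1=0$ is the positive weight part of the integral of
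\eqref{df1} from $0$ to $T$. The expansion
$$
V^r=\sum_{0\le l\le r/2}\Bigl(\binom rl-\binom r{l-1}\Bigr)L^l\Sym^{r-2l}V
$$
shows that $D_1$ has the stated form. The coefficient of $u^wv^0$ in \eqref{df1} is
$-s_{w+1}e^tt^{w-1}/(w-1)!$, with primitive $-s_{w+1}e^t\sum_{l<w}(-t)^l/l!$. This gives
$d_w(0)$.

Modulo terms of weight greater than $2$, we have $I(V^0)=L$, $I(V^2)=-1$ and
$I(V^r)=-1-(r-1)L$ for even $r\ge4$. To this order, the sum in \eqref{df1} equals
$$
1-\cosh t+L\bigl(\cosh t-t\sinh t+\tfrac12t^2\bigr).
$$
The coefficient of $L$ in \eqref{df1} is therefore
$(t+\frac12t^2)e^t+\frac12(1+e^{2t})-te^{2t}$. It has the primitive
$\frac12\bigl(t^2e^t+t(1-e^{2t})+e^{2t}\bigr)$, so its integral from $0$ to $T$ is
$\frac12T^2$.
\end{proof}

\section{Euler characteristics of moduli spaces of curves in fixed weight}

Let $\chi_k(\cM_{g,n})=\sum_l(-1)^l\dim\gr^W_kH^l_c(\cM_{g,n})$. The constant which appears
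in odd weight is
$$
\gamma_{11}=-6.438\ldots-i\cdot11.899\ldots\,,
$$
whose real and imaginary parts are both non-zero.

\begin{theorem}\label{weights}
Fix $n\ge0$ and $j$, and let $g\to\infty$.

\noindent(a) If $j\ge1$ and $g+j$ is even,
$$
\chi_{2j}(\cM_{g,n})\sim(-1)^{n+(g+j)/2}\,\frac{2\pi^j}{j!}\,\frac{(g+n+j-2)!}{(2\pi)^g}.
$$

\noindent(b) If $j\ge1$ and $g+j$ is odd,
$$
\chi_{2j}(\cM_{g,n})\sim(-1)^{n+(g+j-1)/2}\,\frac{2\pi^{j-1}(n-2\pi^2)}{(j-1)!}\,
\frac{(g+n+j-3)!}{(2\pi)^g}.
$$

\noindent(c) If $j\ge0$,
$$
\chi_{2j+11}(\cM_{g,n})\sim(-1)^{n+1}\,\frac{4\pi^j}{j!}\re\bigl(i^{-g-j}\gamma_{11}\bigr)\,
\frac{(g+n+j-2)!}{(2\pi)^g}.
$$

\noindent In each case, the multiplicity of an irreducible representation $W$ of $\Sy_n$ in
the equivariant Euler characteristic is asymptotic to $\dim(W)/n!$ times the same expression.
\end{theorem}
\begin{proof}
In positive weight, $\Theta$ agrees with $\exp(\Xi)$, where
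$$
\Xi=-\frac{p_1}{\hbar}+\sum_{h=0}^\infty(T\hbar)^{h-1}D_h.
$$
Define the \emph{order} of the monomial $\hbar^mu^av^bp_\nu$ to be $m+\frac12(a+b)+|\nu|$.
For a given weight and a given $|\nu|$, the terms of least order are those which dominate in
\eqref{main}.

Every term of $D_h$ has weight at least $2$, so the terms of $\hbar^{h-1}D_h$ have order at
least $h$. By \eqref{D0} and \eqref{D1}, $\Xi$ is the sum of
$$
\Xi_0=-\frac{p_1+\pi iL}{\hbar},\qquad
\Xi_1=-2\pi^2L-\frac{(1-\frac23\pi^2)L^2+(1+\pi i)Lp_1}{\hbar},
$$
which have orders $0$ and $1$, and of terms of order greater than $1$. A term of $\Xi$ of odd
weight has weight at least $11$, and comes from some $D_h$ with $h\ge1$. Its order is thus at
least $\frac{11}2$, with equality only for $-\gamma_{11}(u^{11}+v^{11})$.

To find $\chi_k(\cM_{g,n})$, we take the coefficient of $p_1^n/n!$ and sum over $a+b=k$. In
weight $2j$, the terms of order $0$ and $1$ of $\exp(\Xi)$ are those of $\exp(\Xi_0)$ and
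$\exp(\Xi_0)\Xi_1$. They are multiples of $L^j$, and give
\begin{equation}\label{two-terms}
\begin{aligned}
c_{-n-j}&=(-1)^n\frac{(-\pi i)^j}{j!},\\
c_{1-n-j}&=(-1)^n\Bigl(\frac{(-\pi i)^{j-1}}{(j-1)!}\,(n-2\pi^2+n\pi i)
-\frac{(-\pi i)^{j-2}}{(j-2)!}\,\bigl(1-\tfrac23\pi^2\bigr)\Bigr),
\end{aligned}
\end{equation}
where the last term is absent if $j=1$. If $g+j$ is even, $i^{-g}c_{-n-j}$ is real, and we
obtain (a). If $g+j$ is odd, it is purely imaginary, and
$$
\re(i^{-g}c_{1-n-j})=(-1)^{n+(g+j-1)/2}\,\frac{\pi^{j-1}(n-2\pi^2)}{(j-1)!}.
$$
This is non-zero, since $2\pi^2$ is not an integer, and (b) follows.

In odd weight, the terms of least order are $-\gamma_{11}(u^{11}+v^{11})\exp(\Xi_0)$. In
weight $2j+11$, they give $c_{-n-j}=-2\gamma_{11}(-1)^n(-\pi i)^j/j!$, which proves (c).

None of the terms which we have used involves $p_d$ for $d\ge2$. The coefficients of the
$p_\nu$ with $|\nu|=n$ and $\nu\ne(1^n)$ are therefore smaller than that of $p_1^n$ by a factor
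$O(1/g)$. Since $p_1^n$ is the characteristic of the regular representation, the last
assertion follows.
\end{proof}

The case $j=n=0$ of (c) is the theorem of Canning, Larson, Payne and Willwacher \cite{CLPW1}.
Combining \eqref{weights} with \eqref{upper}, we obtain the result on cohomology announced in
the introduction.

\begin{corollary}\label{dimension}
Fix $n\ge0$ and $k>0$, and let $c<(2\pi e)^{-1}$ be positive. If $k\in\{1,3,5,7,9\}$, then
$\gr^W_kH^\bullet_c(\cM_{g,n})=0$. Otherwise, there is a constant $C$ such that for all large
$g$,
$$
(cg)^g\le\dim\gr^W_kH^\bullet_c(\cM_{g,n})\le(Cg)^g,
$$
and the multiplicity of every irreducible representation of $\Sy_n$ satisfies the same bounds.
\end{corollary}

\subsection{Hodge types}
Let $e^{a,b}(\cM_g)$ be the coefficient of $u^av^b$ in the Hodge--Deligne polynomial of $\cM_g$.
Let $\cN$ be the additive monoid generated by the odd numbers $w$ with $s_{w+1}>0$, that is, by
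$11$ and the odd numbers from $15$ on:
$$
\cN=\{0,11,15,17,19,21,22,23\}\cup\{\delta\mid\delta\ge25\}.
$$

\begin{theorem}\label{hodge}
For all but finitely many pairs $(a,b)$ of non-negative integers, there are an integer $r$ and
a real number $c\ne0$, both depending on $g$ modulo $4$, such that
$$
e^{a,b}(\cM_g)\sim c\,\frac{(g+r)!}{(2\pi)^g},
$$
and the summand of Hodge type $(a,b)$ of $\gr^WH^\bullet_c(\cM_g,\C)$ has dimension
$g^ge^{O(g)}$. These conclusions hold for every $(a,b)\ne(0,0)$ with $|a-b|\in\cN$.
\end{theorem}
\begin{proof}
Set all $p_d$ to zero. By symmetry, we may suppose that $\delta=a-b\ge0$. By \eqref{growth}, it
suffices to show that the coefficient of $u^\delta L^b$ in $\Theta$, a Laurent series in $\hbar$,
has non-zero real and imaginary parts. If $\delta=0$ and $b>0$, this follows from
\eqref{two-terms}. From now on, let $\delta>0$.

Call a polynomial in $T$ with rational coefficients \emph{good} if its two top coefficients are
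non-zero and of opposite signs. The $\gamma_w$ are good, and so is a product of good polynomials.
Since $\pi$ is transcendental, the value of a good polynomial at $T=2\pi i$ has non-zero real and
imaginary parts. Define $\Gamma_x$ by
$$
\sum_{x\in\cN}\Gamma_xu^x=\exp\Bigl(-\sum_ws_{w+1}\gamma_wu^w\Bigr).
$$
Then $\Gamma_0=1$, and $\Gamma_x$ is good for all other $x\in\cN$. Indeed, a product of $l$ factors
$\gamma_w$ contributing to $\Gamma_x$ has degree $x-l$ and occurs with the sign $(-1)^l$, and
$l\equiv x$ modulo $2$. The two top coefficients thus come only from the products with $l$ minimal,
and there is no cancellation among these.

The terms of $\Theta$ with $a-b=\delta$ add up to
$$
u^\delta\exp\Bigl(\frac{D_0}{T\hbar}\Bigr)P(L,\hbar),
$$
where $P\in\C[\![L,\hbar]\!]$, and $u^\delta P$ is the corresponding part of
$\exp(D_1+T\hbar D_2+\cdots)$. Let $b_0$ be the least element of $\cN$ such that
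$b_0+\delta\in\cN$. By \eqref{D1}, $\exp(D_1)$ is a sum of terms $L^lu^xv^y$ with $x,y\in\cN$. If
such a term equals $u^\delta L^{b_0}$, then $y=b_0$ and $l=0$, by minimality. Hence the coefficient
of $L^{b_0}\hbar^0$ in $P$ is $\Gamma_{b_0+\delta}\Gamma_{b_0}$, which is good.

If $\delta\in\cN$, then $b_0=0$. Since $D_0/T=-\pi iL+O(L^2)$, the coefficient of
$u^\delta L^b\hbar^{-b}$ in $\Theta$ is $(-\pi i)^b\Gamma_\delta/b!$, and we are done.

Only finitely many $\delta$ remain, and it suffices to treat each of them for all but finitely many
$b$. Substitute $L=i\xi$. By \eqref{D0},
$$
\frac{D_0}{T}=1-\frac{1-e^{-2\pi\xi}}{2\pi\xi(1+\xi^2)}=\pi\xi+O(\xi^2)
$$
has real coefficients. Let $Q$ be either the real or the imaginary part of the series
$P(i\xi,\hbar)$, taken coefficient by coefficient. We have just seen that $Q\ne0$. Let
$\sum_{l=0}^mq_l\xi^l\hbar^{m-l}$ be its non-zero homogeneous component of least degree. The
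coefficient of $\xi^b\hbar^{m-b}$ in $\exp(D_0/T\hbar)\,Q$ is
$$
\frac{\pi^b}{b!}\sum_{l=0}^mq_l\pi^{-l}\,b(b-1)\cdots(b-l+1).
$$
The sum is a non-zero polynomial in $b$, so it vanishes for only finitely many $b$. For all but
finitely many $b$, the coefficient of $\xi^b$ in $\exp(D_0/T\hbar)P$ thus has non-zero real and
imaginary parts. The coefficient of $L^b$ differs from it by a power of $i$.
\end{proof}

Some exceptions are unavoidable: the Hodge types of weight $1$, $3$, $5$, $7$ and $9$ do not occur
at all.

\subsection{Remarks}
(a) For $j=1$ and $n=0$, Theorem \eqref{weights} shows that when $g$ is large, $\chi_2(\cM_g)$ is
negative for $g\equiv0,1$ and positive for $g\equiv2,3$ modulo $4$. Payne and Willwacher \cite{PW2}
conjectured this pattern for all $g\ge23$. Their table also provides a numerical check. It gives
$\chi_2(\cM_{49})\approx-6.048\cdot10^{22}$ and $\chi_2(\cM_{50})\approx6.048\cdot10^{22}$, while
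our leading terms are $\mp48!/(2\pi)^{48}\approx\mp6.043\cdot10^{22}$.

(b) Theorems \eqref{closed} and \eqref{main} also hold if $\cA^0$ is the commutative operad
concentrated in genus $0$. In this case $A_0=(E_1-1-h_1-h_2)/\hbar$, and the only change is that the
factors $1-\hbar^n$ are omitted throughout.

(c) Our estimates are for fixed $k$ and $n$, and we make no claim when these grow with $g$. Nor have
we determined the finite set of exceptions in \eqref{hodge}, since our argument makes it depend on
cohomology in genus at least $2$ which has not been calculated. Finally, we do not know whether the
lower bound of \eqref{dimension} holds for $k=0$ and odd $g$. By the asymptotic formula of
\cite{Bo2}, a proof for $\cM_g$ would have to find classes which cancel in the Euler characteristic.

\end{document}
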